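\documentclass{article}

\usepackage[UKenglish]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\mathbf{i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\av}{av}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{$G_2$-monopoles concentrating on coassociative cycles\\ in cylinders over Calabi-Yau $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

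\begin{abstract}
Donaldson and Segal predicted that coassociative submanifolds should give rise to $G_2$-monopoles of large mass. This is proved here for the $G_2$-manifolds $\R\times Z$, where $Z$ is any complete Calabi-Yau $3$-fold with enough volume growth to allow a monopole of finite mass. Every compact connected coassociative cycle, possibly singular or with multiplicities, is the concentration locus of a family of smooth $SO(3)$-monopoles.

The solutions come from a Hermitian Yang-Mills problem, which also yields an extension to all dimensions of Donaldson's classification of monopoles by rational maps.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

This article constructs $G_2$-monopoles whose energy concentrates along a prescribed coassociative cycle. No symmetry is assumed of the cycle, and it need not be smooth.

On a noncompact $G_2$-manifold $M$ with coassociative form $\psi$, a \emph{monopole} is a connection $A$ and a Higgs field $\Phi$ such that $F_A\wedge\psi=*d_A\Phi$. Its \emph{mass} is the limit of $|\Phi|$ at infinity. Donaldson and Segal \cite{DS} proposed that monopoles of large mass should correspond to compact coassociative submanifolds $N$. Such a monopole should look like a Dirac monopole away from $N$, and like the Prasad-Sommerfield solution on the $3$-planes normal to $N$.

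There has been real progress on passing from monopoles to cycles. Fadel, Nagy and Oliveira \cite{FNO} described the behaviour of monopoles on asymptotically conical ends, and Parise, Pigati and Stern \cite{PPS} and Y. Li \cite{Li} extracted calibrated cycles from large mass limits. The opposite passage is the \emph{realisation problem}: given $N$, find the monopoles. To my knowledge it has been solved only by reduction to three dimensions or to ordinary differential equations. The main instances are Oliveira's cohomogeneity one solutions on the Bryant-Salamon manifolds \cite{Oli1} and, for the analogous Calabi-Yau equation, on the Stenzel metric \cite{Oli2}.

The method used here is that of S\'a Earp \cite{SaE} for $G_2$-instantons. He uses a circle factor to turn the equation into a Hermitian Yang-Mills (HYM) problem, and solves it on truncations, against a reference metric built from HYM metrics on the slices at infinity. His uniform estimate rests on the weak subharmonicity of the top eigenvalue comparing two metrics: a large maximum must persist over a large region, where it can be ruled out by other means. For $M=\R\times Z$ I apply this scheme on the $4$-fold $S^1\times M$, in three steps:
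\begin{description}
\item[(1)] to construct a monopole of any mass from a compact divisor in $Z$ and a line bundle trivialised along it;
\item[(2)] to show that every monopole of K\"ahler type, of finite mass and energy, arises in this way;
\item[(3)] to make the estimates uniform in the mass, and so identify the limit.
\end{description}
In step (3) a large maximum is ruled out by the small capacity of a tube around $N$, which replaces the Chern-Weil bound of \cite{SaE}.

Several ingredients are borrowed from dimension three. When $Z=\C$, steps (1) and (2) give Donaldson's theorem on rational maps \cite{Don1}. The description by scattering along lines is due to Hitchin \cite{Hit} and Hurtubise \cite{Hur}, and Jarvis \cite{Jar} constructed Euclidean monopoles by solving for a Hermitian metric. Other three-dimensional geometries are treated in \cite{CH,Moc}. The use of a Green function to bound HYM metrics is found in \cite{NR}.

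The manifolds $\R\times Z$ have holonomy in $SU(3)$. The realisation problem for holonomy exactly $G_2$ is not solved here.

\section*{Summary}
\addcontentsline{toc}{section}{Summary}

\emph{Section \ref{sec background}} writes the monopole equation over $M=\R\times Z$ for any complete K\"ahler manifold $Z$ with $\mathrm{Ric}\geq0$, and converts it into a HYM problem. One assumes that $M$ is non-parabolic, since otherwise every bounded Higgs field is parallel. \emph{Section \ref{sec HYM}} solves the problem and proves the converse:

\newtheorem*{thmA}{Theorem \ref{thm classification}}
\begin{thmA}
For each $m>0$, K\"ahler $SO(3)$-monopoles on $M$ of mass $m$ and finite energy correspond bijectively to triples $(D,L,p)$. Here $D\subset Z$ is a compact effective divisor, $L\to Z$ is a HYM line bundle and $p$ is a trivialisation of $L|_D$. The energy is $2\pi m\vol(D)$.
\end{thmA}

\emph{Section \ref{sec uniform}} contains the mass-uniform estimate and identifies the limit $m\to\infty$ (\emph{Theorem \ref{thm limit}}). The main result follows in \emph{Section \ref{sec conclusion}}:

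\newtheorem*{thmB}{Theorem \ref{thm main}}
\begin{thmB}
Let $Z$ be a complete Calabi-Yau $3$-fold with $M=\R\times Z$ non-parabolic, and let $N\subset M$ be any nonzero compact connected coassociative cycle. There are smooth $G_2$-monopoles $(A_m,\Phi_m)$ of every mass $m>0$ such that
\[
\frac1m|d_{A_m}\Phi_m|^2\,d\!\vol\longrightarrow2\pi[N]\qquad\text{as } m\to\infty .
\]
They converge to a Dirac monopole away from $N$. At each smooth point of $N$ of multiplicity one, they blow up to the Prasad-Sommerfield monopole.
\end{thmB}

\emph{Subsection \ref{subsec examples}} gives examples, and a condition under which all $G_2$-monopoles are of K\"ahler type. The standard results used in the proofs are stated in \emph{Appendix \ref{app}}, as (F1)--(F7).

\section{Monopoles over K\"ahler cylinders}\label{sec background}

\subsection{Background on the monopole equation}

Throughout, $(Z,\omega)$ is a connected complete K\"ahler manifold of complex dimension $n\geq1$ with $\mathrm{Ric}\geq0$. The product $M=\R_t\times Z$ is oriented by $dt\wedge\omega^n$, and $\Delta$ is its Laplacian, with the sign of $\sum\partial_i^2$. I assume that $M$ is \emph{non-parabolic}, that is, it has a minimal positive Green function $G$. By (F1) this means
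\[
\int_1^\infty\frac{ds}{\vol B_Z(z,s)}<\infty .
\]
In particular $Z$ has infinite volume. The potential of a measure $\nu$ is written $G*\nu$, so that $\Delta (G*\nu)=-\nu$.

Write $\av_Uu$ for the average of $u$ over $U$, and $B_R$ for the balls about a fixed point of $M$. Say that $u$ \emph{tends to zero in mean} if $\av_{B_R}|u|\to0$ as $R\to\infty$. This holds for integrable functions, and for locally integrable functions which tend to zero at infinity. It also holds for functions supported in $\R\times K$, with $K$ compact, whose $L^1$ norms over unit slabs are bounded. By (F3), a nonnegative subharmonic function which tends to zero in mean vanishes.

\begin{definition}
A \emph{K\"ahler monopole} is a smooth connection $A$ on an $SO(3)$-bundle over $M$, and a section $\Phi$ of the adjoint bundle, such that
\begin{equation}\label{eq monopole}
F_A\wedge\frac{\omega^{n-1}}{(n-1)!}=*d_A\Phi,\qquad F_A^{0,2}=0\ \text{ on each slice }\{t\}\times Z .
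\end{equation}
It has \emph{mass} $m$ if $|\Phi|\to m$ at infinity, and its \emph{energy} is $\int_M|d_A\Phi|^2$. Here $|\Phi|^2=-\frac12\tr\Phi^2$ in a local $SU(2)$ lift.
\end{definition}

For $n=1$ this is the Bogomolny equation. If $Z$ is a Calabi-Yau $3$-fold with holomorphic volume form $\Omega$, then $M$ has the torsion-free $G_2$-structure $dt\wedge\omega+\mathrm{Re}\,\Omega$, with dual form
\begin{equation}\label{eq psi}
\psi=\tfrac12\omega^2-dt\wedge\mathrm{Im}\,\Omega .
\end{equation}
The second condition in (\ref{eq monopole}) says that $F_A\wedge dt\wedge\mathrm{Im}\,\Omega=0$. So K\"ahler monopoles are exactly the $G_2$-monopoles which are holomorphic on the slices. Our energy is what is usually called the intermediate energy.

\subsection{Relation with Hermitian Yang-Mills}

In a local lift, put $\phi=\ii\Phi$ and $F_A=F_Z+dt\wedge e$. The first equation in (\ref{eq monopole}) splits as
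\[
\ii\Lambda F_Z=\nabla_t\phi,\qquad e=\partial_A\phi-\db_A\phi .
\]
The second of these says that $\nabla_t-\phi$ commutes with $\db_A$. Transport by $\nabla_t-\phi$ therefore identifies all the slices with one holomorphic $\pp^1$-bundle over $Z$, locally of the form $\pp(\E)$. The unitary structure becomes a family of Hermitian metrics $H(t)$ on $\E$.

From now on a \emph{metric} is a Hermitian metric on the pull-back of $\E$ to $M$, taken up to a positive factor. In a local holomorphic frame I always normalise $\det H=1$, and regard wedge products of two sections as functions. Then $\phi=\frac12H^{-1}\partial_tH$, and the remaining equation is
\begin{equation}\label{eq HYM}
\hat F_H:=\partial_t\left(H^{-1}\partial_tH\right)-2\ii\Lambda F_{H(t)}=0 .
\end{equation}
Conversely, any solution of (\ref{eq HYM}) defines a K\"ahler monopole. Equation (\ref{eq HYM}) is the HYM equation for an $S^1$-invariant metric over the K\"ahler manifold
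\[
Y=\R_t\times S^1_\theta\times Z ,
\]
where $t+\ii\theta$ is a holomorphic coordinate. The Chern connection on $Y$ is $A-\Phi\,d\theta$.

As in \cite{Don2,SaE}, two metrics are compared by
\[
\dist(H,H'):=\log\left(\text{largest eigenvalue of }H^{-1}H'\right).
\]
At each point this is the distance in hyperbolic $3$-space, and the path $t\mapsto H(t)$ has speed $2|\phi|$. By (F6), the distance between two solutions is subharmonic.

The next lemma is an inequality of Modica type \cite{Mod}.

\begin{lemma}\label{lem modica}
A K\"ahler monopole satisfies $\Delta|\phi|^2=2|\nabla\phi|^2$. If $|\phi|\leq m$ everywhere, then
\[
|\nabla_t\phi|\leq C_0\left(m^2-|\phi|^2\right),\qquad C_0=C_0(n).
\]
\end{lemma}
\begin{proof}
The curvature $F$ on $Y$ is a harmonic $2$-form, and $F(\partial_\theta,\cdot)=\nabla\Phi$. Since $\partial_\theta$ is parallel, $\nabla^*\nabla\phi=0$, which gives the first claim.

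Now take the $(t,\theta)$ component of the Weitzenb\"ock formula for $F$. The Riemannian terms vanish, because $\partial_t$ and $\partial_\theta$ are parallel. The quadratic term is a multiple of $\sum_j[F_{tj},F_{\theta j}]$. As $F$ has type $(1,1)$, both factors have norm $|\nabla\phi|$. Kato's inequality then gives $\Delta|\nabla_t\phi|\geq-2C_0|\nabla\phi|^2$. Hence
\[
u:=|\nabla_t\phi|-C_0(m^2-|\phi|^2)
\]
is subharmonic, and $u^+\leq|\nabla\phi|$. Testing the first claim against the square of a cut-off gives $\av_{B_R}|\nabla\phi|^2\leq Cm^2R^{-2}$. So $u^+$ tends to zero in mean, and vanishes.
\end{proof}

On a parabolic manifold a bounded subharmonic function is constant. The first claim thus shows that non-parabolicity is necessary for monopoles of finite mass and positive energy.

\subsection{Scattering data and Dirac monopoles}

\begin{definition}
A \emph{datum} $(D,L,p)$ consists of:
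\begin{itemize}
\item a compact effective divisor $D\subset Z$, possibly zero;
\item a holomorphic line bundle $L\to Z$, with a Hermitian metric $\ell$ such that $\Lambda F_\ell=0$;
\item a holomorphic trivialisation $p$ of $L$ over the complex subspace $D$.
\end{itemize}
An isomorphism of data is a holomorphic isometry preserving $p$. The \emph{standard datum} of $D$ has $L=\oo$, $\ell=1$ and $p=1$.
\end{definition}

Suppose $\pp(\E)$ has two distinct holomorphic sections, given by line subbundles $L_\pm$ with local frames $s_\pm$. The functions $\sigma:=s_+\wedge s_-$ define a divisor $D$. Over $D$ the two subbundles coincide, and this trivialises $L:=L_+\otimes L_-^{-1}$ there.

Conversely, given $(D,L,p)$, let $\E$ be the dual of the kernel of
\[
L^*\oplus\oo\to\oo_D,\qquad(a,b)\mapsto a(p)-b .
\]
It contains $L_+=L$ and $L_-=\oo$ as subbundles. If $s_+$ extends $p$ and $s_-=1$, then $s_-$ and $(s_+-s_-)/\sigma$ form a local frame of $\E$. These two constructions are inverse to each other. The metric $\ell$ is recorded by the local harmonic functions $\lambda:=\log|s_+\otimes s_-^{-1}|^2_\ell$.

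Let $N=\{0\}\times D$, and let $[N]$ be its volume measure, counted with multiplicities. Put
\[
g:=4\pi\,G*[N],\qquad v(t,z):=\int_0^tg(s,z)\,ds .
\]
The function $g$ is even in $t$ and tends to zero at infinity. The distribution $\Delta v+2\pi\sgn(t)[\R\times D]$ is independent of $t$ and odd in $t$, so it vanishes. Together with the Poincar\'e-Lelong formula, this gives
\begin{equation}\label{eq laplacians}
\Delta v=-2\pi\sgn(t)[\R\times D],\qquad\Delta\log|\sigma|=2\pi[\R\times D].
\end{equation}
So the local functions
\[
y_\pm:=\log|\sigma|\pm\left(v+\tfrac12\lambda\right)
\]
are subharmonic. Moreover, $y_+$ is harmonic away from $(-\infty,0]\times D$, and $y_-$ is harmonic away from $[0,\infty)\times D$.

\begin{definition}
The \emph{Dirac metric} $H_\infty$ of mass $m$ is defined over $\R\times(Z\setminus D)$ by
\[
s_+\perp s_-,\qquad|s_\pm|^2=e^{y_\pm\mp2mt}.
\]
A metric $H$ is \emph{asymptotic to the datum} if $\dist(H,H_\infty)$ tends to zero in mean.
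\end{definition}

This does not depend on the frames, and $H_\infty$ solves (\ref{eq HYM}). Its monopole is abelian, of the form $(A_D,(m-\frac g2)\tau)$ with $\tau$ a parallel unit section. Up to gauge, $A_D$ does not depend on $m$. Since $y_\pm$ are smooth where they are harmonic, $A_D$ extends to $M\setminus N$. This is the \emph{Dirac monopole} of the datum.

\section{Hermitian Yang-Mills problem}\label{sec HYM}

Fix a datum and a mass $m>0$. If $D=0$ then $H_\infty$ is already a smooth solution, with zero energy. So assume $D\neq0$ until \emph{Subsection \ref{subsec converse}}.

\subsection{The reference metric}

Let $\varrho(z)$ be the distance from $z$ to $D$. Cover $\{\varrho\leq2\}$ by finitely many charts with fixed frames, and fix a smooth $t$-independent metric $B$ on $\E$.

Given a smooth projection $\pi:\E\to L_+$ over an open set of $Z$, define a metric $H_+^\pi$ away from $(-\infty,0]\times D$ by
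\[
L_+\perp\ker\pi,\qquad|s_+|^2=e^{y_+-2mt}.
\]
The norm it induces on $\mathrm{Hom}(\E/L_+,L_+)$ is comparable to $e^{y_+-2mt}$ times that of $B$. Two such metrics differ by a unipotent matrix, so
\begin{equation}\label{eq two projections}
\dist(H_+^\pi,H_+^{\pi'})\leq2\log\left(1+Ce^{y_+-2mt}|\pi-\pi'|_B\right).
\end{equation}
The induced metrics on $L_+$ and $\E/L_+$ are HYM over $Y$, and the second fundamental form is $\db\pi$ up to sign. The Gauss-Codazzi formula therefore gives
\begin{equation}\label{eq gauss}
|\hat F_{H^\pi_+}|\leq C(b+b^2),\qquad b:=e^{y_+-2mt}\left(|\nabla\db\pi|_B+(1+|\nabla y_+|)\,|\db\pi|_B\right).
\end{equation}
In particular, if $\pi$ is holomorphic then $H_+^\pi$ is a solution, and its monopole is the Dirac monopole. Metrics $H_-^\pi$ are defined symmetrically, using $L_-$.

For $0<\varepsilon\leq\frac12$, choose $\chi:Z\to[0,1]$ equal to $0$ for $\varrho\leq\varepsilon/2$ and to $1$ for $\varrho\geq\varepsilon$, with $|\nabla^k\chi|\leq C\varepsilon^{-k}$ for $k\leq2$. Let $\pi_\pm^\infty$ be the projection onto $L_\pm$ along $L_\mp$, and let $\pi_\pm^B$ be the $B$-orthogonal projection. Set $\pi_\pm:=\chi\pi^\infty_\pm+(1-\chi)\pi^B_\pm$.

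\begin{definition}
The \emph{core} is $\T:=\{|t|\leq\varepsilon,\ \varrho\leq\varepsilon\}$. The \emph{reference metric} $H_0$ on $M\setminus\T$ is $H_+^{\pi_+}$ for $t\geq0$ and $H_-^{\pi_-}$ for $t\leq0$.
\end{definition}

Both formulae give $H_\infty$ where $\varrho\geq\varepsilon$, so $H_0$ is smooth.

\begin{lemma}\label{lem reference}
There are constants $C$ and $\nu$, independent of $\varepsilon$ and uniform for $m\geq1$, such that:
\begin{enumerate}[(1)]
\item $\hat F_{H_0}$ is supported in $\{\varrho\leq\varepsilon\}$, and $|\hat F_{H_0}|\leq C\varepsilon^{-\nu}e^{-m|t|}$;
\item $\dist(H_0,B)\leq C\left(m|t|+\log\frac1\varepsilon\right)$ where $|t|,\varrho\leq1$;
\item $\dist(H_0,H_\infty)\leq C\left(1+\left|\log|\sigma|\right|\right)$ where $\varrho\leq\varepsilon$;
\item $\dist(B,H_\infty)\leq C\left(1+m|t|+\left|\log|\sigma|\right|\right)$ where $|t|,\varrho\leq1$.
\end{enumerate}
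\end{lemma}
\begin{proof}
By symmetry take $t\geq0$, so that $v\geq0$. The function $y_+$ is locally bounded above, and $\partial_ty_+=g$ tends to zero at infinity. Hence
\begin{equation}\label{eq y bounds}
\log|\sigma|-C\leq y_+\leq C+\tfrac12mt .
\end{equation}
Also $|\pi_+^\infty|_B\leq C/|\sigma|$. Statement (3) now follows from (\ref{eq two projections}).

For $\varepsilon\leq t\leq1$, the function $y_+$ is harmonic on the ball of radius $\varepsilon$ and has bounded $L^1$ norm there, so $|\nabla y_+|\leq C\varepsilon^{-2n-2}$. For $t\geq1$, its gradient grows at most linearly, since $\nabla g$ is bounded. By the \L ojasiewicz inequality, $\pi_+$ and its first two derivatives are bounded by a power of $1/\varepsilon$. So (\ref{eq gauss}) and (\ref{eq y bounds}) give (1).

For any $\pi$, change first the complement of $L_+$ and then its norm. This gives
\[
\dist(H_+^\pi,B)\leq C+2\log(1+|\pi|_B)+|y_+-2mt| .
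\]
With $\pi=\pi^\infty_+$ this proves (4). For (2) it remains to show that $y_+\geq-C\log\frac1\varepsilon$ outside the core. Where $\varrho\geq\varepsilon$ this follows from (\ref{eq y bounds}) and the \L ojasiewicz inequality. Where $t>\varepsilon$, the function $C-y_+$ is positive and harmonic on a ball of radius $\varepsilon$. By (F3) and (\ref{eq y bounds}), it is bounded by a multiple of the average of $1+|\log|\sigma||$ over that ball. A small negative power of $|\sigma|$ is locally integrable, so Jensen's inequality bounds this average by $C\log\frac1\varepsilon$.
\end{proof}

\subsection{Existence and uniqueness of solutions}

\begin{lemma}\label{lem potential}
For $K\subset Z$ compact and $a>0$, one has $G*\left(e^{-a|t|}1_{\R\times K}\right)\leq C\min(g,1)$.
\end{lemma}
\begin{proof}
We may assume $K$ has positive measure. The function $u=G*1_{[0,1]\times K}$ is positive and $C^1$. It is harmonic outside a compact set and tends to zero at infinity. So $u\leq C\min(g,1)$, by the maximum principle. By (F2), $|\partial_t\log u|\leq C/(1+|t|)$, hence $u(t-k,z)\leq C(1+|k|)^Cu(t,z)$ for $k\in\mathbb Z$. Multiply by $e^{-a|k|}$ and sum over $k$.
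\end{proof}

\begin{proposition}\label{prop existence}
There is a unique smooth solution $H$ of (\ref{eq HYM}) on $M$ which is asymptotic to the datum. For each $\varepsilon$, it satisfies $\dist(H,H_0)\leq Cg$ outside a compact set.
\end{proposition}
\begin{proof}
Modify $H_0$ near the core so that it is smooth on all of $M$. Exhaust $M$ by smooth compact domains $M_j$. By (F5) there is a HYM metric $H_j$ over $S^1\times M_j$ equal to $H_0$ on the boundary. It is unique, hence $S^1$-invariant.

By (F6), $\dist(H_j,H_0)-G*|\hat F_{H_0}|$ is subharmonic, and it is nonpositive on the boundary. \emph{Lemmas \ref{lem reference}} and \emph{\ref{lem potential}} then give
\[
\dist(H_j,H_0)\leq C\min(g,1).
\]
By (F7), a subsequence converges smoothly on compact sets to a solution $H$ with the same bound. \emph{Lemma \ref{lem reference}} (3) and (4) show that $H$ is asymptotic to the datum.

The distance between two such solutions is subharmonic and tends to zero in mean, so it vanishes. In particular $H$ does not depend on $\varepsilon$.
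\end{proof}

\subsection{Mass and energy}

\begin{proposition}\label{prop mass}
The monopole of \emph{Proposition \ref{prop existence}} satisfies
\[
|\phi|\leq m,\qquad|\phi|\to m\ \text{ at infinity},\qquad\int_M|\nabla\phi|^2=2\pi m\vol(D).
\]
\end{proposition}
\begin{proof}
For $a>0$, the function $d_a:=\dist(H(t+a),H(t))$ is subharmonic, because translates of solutions are solutions. Near infinity $H_0$ is diagonal in a $t$-independent splitting, so the corresponding distance for $H_0$ is $|2ma-\int_t^{t+a}g|$. Hence $d_a\to2ma$ at infinity, and $d_a\leq2ma$ everywhere. Letting $a\to0$ gives $|\phi|\leq m$.

Next, $d_1\leq\int_t^{t+1}2|\phi|$, so $\int_t^{t+1}(m-|\phi|)\to0$ at infinity. By \emph{Lemma \ref{lem modica}}, $|\phi|$ is uniformly Lipschitz in $t$. Therefore $|\phi|\to m$.

It follows that $m^2-|\phi|^2=G*\mu$, where $\mu=2|\nabla\phi|^2d\!\vol$. To find the total mass of $\mu$, take points $x_k=(0,z_k)$ with $r_k:=\varrho(z_k)\to\infty$, and let $U_k=B(x_k,r_k/4)$. On the ball of twice that radius, $H_0=H_\infty$ and $g$ is comparable to $g_k:=g(x_k)$, by (F2). So $h:=H_\infty^{-1}H$ satisfies $|h-1|\leq Cg_k$ there.

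Let $\nabla$ denote for a moment the Chern connection of $H_\infty$ over $Y$. By (F6), and since $\det h=1$,
\[
\Delta\tr h\geq c|\nabla h|^2,\qquad|d\tr h|=|\tr((1-h^{-1})\nabla h)|\leq Cg_k|\nabla h| .
\]
Testing against the square of a cut-off gives $\av_{U_k}|\nabla h|^2\leq Cg_k^2r_k^{-2}$. The difference of the two Higgs fields is a component of $h^{-1}\nabla h$, and the Higgs field of $H_\infty$ has norm $m-g/2$. Hence
\begin{equation}\label{eq ratio}
\av_{U_k}\,(m^2-|\phi|^2)=(m+o(1))\av_{U_k}g .
\end{equation}

Fix $y_0\in N$ and put $\gamma_k(y):=\av_{U_k}G(\cdot,y)\big/\av_{U_k}G(\cdot,y_0)$. These functions are uniformly bounded, by (F1) and (F4). They tend to $1$ locally uniformly, by (F2) applied in the variable $y$. Equation (\ref{eq ratio}) says that $\int\gamma_k\,d\mu\to4\pi m\vol(D)$. Fatou's lemma shows that $\mu$ is finite, and dominated convergence then gives $\mu(M)=4\pi m\vol(D)$.
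\end{proof}

\subsection{Asymptotic behaviour of an arbitrary monopole}\label{subsec converse}

\begin{proposition}\label{prop converse}
Every K\"ahler monopole of mass $m>0$ and finite energy is asymptotic to a datum.
\end{proposition}
\begin{proof}
Constants may depend on the monopole. The objects below do not depend on the local lifts. The maximum principle gives $|\phi|\leq m$, so $\nabla_t\phi\to0$ at infinity by \emph{Lemma \ref{lem modica}}.

\medskip
\emph{Step 1: the decaying lines.} Where $|\phi|\geq m/2$, let $P(t,z)$ be the negative eigenline of $\phi$. For a fixed vector $s\in\E_z$, let $\alpha(t)\in[0,\frac\pi2]$ be its angle with $P$ in the metric $H(t)$. Since $\nabla_ts=\phi s$,
\begin{equation}\label{eq angle}
\partial_t\log|s|^2=-2|\phi|\cos2\alpha,\qquad\big|\partial_t\alpha-|\phi|\sin2\alpha\big|\leq C|\nabla_t\phi| .
\end{equation}
Choose $T>1$ and a compact set $K\subset Z$ such that, outside $(-T,T)\times K$, one has $|\phi|\geq m/2$, and $\partial_t\alpha>0$ whenever $\frac\pi8\leq\alpha\leq\frac\pi4$. Let $M_+$ be the set where $t\geq T$ or $z\notin K$.

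In $M_+$, the condition $\alpha\leq\frac\pi8$ is preserved as $t$ decreases, and while it holds $|s|$ decays exponentially in $t$. The wedge product of two fixed vectors is constant. So the lines $P(t',z)$ converge, locally uniformly as $t'\to\infty$, to a line $L_+(z)\subset\E_z$. It is the only line whose vectors decay as $t\to+\infty$. Its angle $\alpha_+$ is at most $\frac\pi8$ on $M_+$, and by (\ref{eq angle})
\begin{equation}\label{eq alpha}
\alpha_+\leq CJ,\qquad J(t,z):=\int_t^\infty e^{-c(t'-t)}|\nabla\phi|(t',z)\,dt' .
\end{equation}
The same estimate holds with $\nabla_t\phi$ in place of $\nabla\phi$, so $\alpha_+\to0$ at infinity in $M_+$. By Young's inequality, $J\in L^2(M)$.

The form $\db P(t')$ takes values in $P^{-2}$. Its norm in $H(t')$ is at most $C|\nabla\phi|$. Its norm in $H(T)$ is no larger, because vectors in $P(t')$ decay on $[T,t']$. By finiteness of the energy, $\db P(t')\to0$ in $L^2_{loc}(Z)$ along a sequence. Hence $L_+$ is holomorphic.

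Symmetrically one obtains $L_-$, decaying as $t\to-\infty$, with angle $\alpha_-$ to the positive eigenline. For $z\notin K$ these two lines are distinct. So they define a compact divisor $D\subset K$, a line bundle $L$ and a trivialisation $p$. It remains to find $\ell$.

\medskip
\emph{Step 2: integrability.} Put $\mu_\pm:=\Delta\log|s_\pm|^2$. For a HYM metric this is a constant multiple of the squared norm of the second fundamental form of $L_\pm$ over $Y$. Thus, on $M_+$,
\[
\mu_+\ \text{ is comparable to }\ \frac{|\gamma|^2}{|s_+|^4}+|\phi|^2\sin^22\alpha_+,\qquad\gamma:=s_+\wedge\partial_{H(t)}s_+ .
\]
Since $\partial_t(H^{-1}\partial H)=2\partial_H\phi$, one has $|\partial_t\gamma|\leq C|\nabla\phi||s_+|^2$. So $\gamma$ has a limit as $t\to+\infty$, for almost every $z$.

This limit vanishes almost everywhere. Otherwise the integral of $\mu_+$ over $[t,t+1]\times U$ would grow exponentially, for some coordinate ball $U$. But that integral is $O(t)$, by integration by parts, because $\log|s_+|^2=O(t)$. Integrating $\partial_t\gamma$ from $+\infty$ now gives $|\gamma|\leq CJ|s_+|^2$. Hence $\mu_+\leq CJ^2$ on $M_+$, and
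\begin{equation}\label{eq mu}
\int_{t\geq-1}\mu_+<\infty,\qquad\text{and likewise}\quad\int_{t\leq1}\mu_-<\infty .
\end{equation}

Consider next
\[
f:=\log\frac{|s_+||s_-|}{|\sigma|}=-\log\sin\angle(L_+,L_-)\geq0 .
\]
For $z\notin K$, one has $f+|\partial_tf|\leq C(\alpha_+^2+\alpha_-^2)$ by (\ref{eq angle}), and this is integrable by (\ref{eq alpha}).

For $z\in K$, one has $|\partial_tf|\leq2m$, and I claim $f\leq C+|\log|\sigma||$. This is clear for $|t|\leq T$. For $t\geq T$, the function $f$ decreases as long as $s_-$ makes an angle at most $\frac\pi4$ with $P$. Once that angle exceeds $\frac\pi4$ it stays so, and then $\angle(L_+,L_-)\geq\frac\pi8$. The case $t\leq-T$ is symmetric. In particular, $f$ tends to zero in mean.

\medskip
\emph{Step 3: the metric on $L$.} The local functions
\[
u:=\log\frac{|s_+|^2}{|s_-|^2}-2v+4mt
\]
transform like the logarithm of a metric on $L$. Let $\vartheta(t)$ be a smooth function equal to $\sgn t$ for $|t|\geq1$. By (\ref{eq laplacians}),
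\[
\Delta(u+2\vartheta f)=(1+\vartheta)\mu_+-(1-\vartheta)\mu_-+4\pi(\sgn t-\vartheta)[\R\times D]+4\vartheta'\partial_tf+2\vartheta''f .
\]
By Step 2 the right-hand side is a finite signed measure $\nu$. So
\[
\lambda:=u+2\vartheta f+G*\nu
\]
is harmonic, and $\lambda-u$ tends to zero in mean, by (F4).

The derivative $\partial_tu$ also tends to zero in mean. Indeed, it is bounded by $8m+2g$, and for $z\notin K$ it tends to zero at infinity by (\ref{eq angle}). So for each $a$ the global harmonic function $\lambda(t+a)-\lambda(t)$ tends to zero in mean, and therefore vanishes. Thus $\lambda$ is independent of $t$, and defines a HYM metric $\ell$ on $L$.

Finally, let $H'$ be the metric which makes $s_+$ and $s_-$ orthogonal, with the same ratio of norms as $H$. Then $\cosh\dist(H,H')=e^f$ and $\dist(H',H_\infty)=\frac12|u-\lambda|$. Hence
\[
\dist(H,H_\infty)\leq C\left(f+\sqrt f\right)+\tfrac12|u-\lambda| ,
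\]
which tends to zero in mean.
\end{proof}

Putting together existence and its converse, one obtains the classification:

\begin{theorem}\label{thm classification}
Let $Z$ be a connected complete K\"ahler manifold with $\mathrm{Ric}\geq0$ and $\R\times Z$ non-parabolic, and let $m>0$. Then \emph{Proposition \ref{prop existence}} defines a bijection
\[
\boxed{\left\{\begin{array}{c}\text{data }(D,L,p)\\ \text{up to isomorphism}\end{array}\right\}\longleftrightarrow\left\{\begin{array}{c}\text{K\"ahler monopoles of mass $m$ and}\\ \text{finite energy, up to gauge}\end{array}\right\}}
\]
and the monopole of $(D,L,p)$ has energy $2\pi m\vol(D)$.
\end{theorem}
\begin{proof}
The map is well defined by \emph{Propositions \ref{prop existence}} and \emph{\ref{prop mass}}. It is surjective by \emph{Proposition \ref{prop converse}} and uniqueness. For injectivity, the bound on $\dist(H,H_0)$ shows that $L_\pm$ are the decaying lines of the monopole, so $D$, $L$ and $p$ can be recovered from it. Two admissible metrics $\ell$ would differ by a harmonic function tending to zero in mean, so they coincide.
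\end{proof}

When $D\neq0$ the monopole is not abelian. Indeed, the Higgs field of an abelian monopole of finite mass is a bounded harmonic function, hence constant by (F2).

\section{Mass-uniform convergence}\label{sec uniform}

Fix a datum with $D\neq0$, and let $H$ be the solution of mass $m$. In this \emph{Section} $m$ is large, and constants do not depend on it. The radius of the core is
\[
\varepsilon:=\kappa\,\frac{\log m}{m},\qquad\kappa:=2\nu+4 .
\]
With this choice, \emph{Lemma \ref{lem reference}} (1) gives
\begin{equation}\label{eq small error}
|\hat F_{H_0}|\leq m^{-1}e^{-|t|/2}\,1_{\{\varrho\leq1\}}\qquad\text{on }M\setminus\T .
\end{equation}

\subsection{A bound on the core}

There is no model solution near a singular point of $D$, so the core must be controlled without one. Its capacity is measured by $g$.

\begin{lemma}\label{lem capacity}
One has $\varepsilon g\geq c$ on $\T$. For $x\in\T$ and $\rho\leq1$, one has $\av_{B(x,\rho)}g\leq C/\rho$.
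\end{lemma}
\begin{proof}
On compact sets, $G(x,y)$ is comparable to $d(x,y)^{1-2n}$. By Lelong's monotonicity formula, a ball of radius $r\leq1$ centred on $N$ has $[N]$-measure comparable to $r^{2n-2}$. The first claim follows by integrating over one such ball of radius $\varepsilon$. For the second, the part of $N$ within distance $2\rho$ of $x$ contributes at most $C/\rho$ to the average. The part at distance about $r=2^k\rho$ contributes at most $C/r$.
\end{proof}

\begin{proposition}\label{prop uniform}
For all large $m$,
\[
\boxed{\ \dist(H,B)\leq C\log m\ \text{ on }\T,\qquad\dist(H,H_0)\leq C\frac{(\log m)^2}{m}\,g\ \text{ on }M\setminus\T .\ }
\]
\end{proposition}
\begin{proof}
Let $S:=\sup_\T\dist(H,B)$, which is finite for each $m$. By \emph{Lemma \ref{lem reference}} (2), $\dist(H,H_0)\leq S+C\log m$ along $\partial\T$. This distance also tends to zero at infinity. On $M\setminus\T$ the function $g$ is harmonic, and we may use it as a barrier. The maximum principle, with (F6), (\ref{eq small error}) and \emph{Lemmas \ref{lem potential}} and \emph{\ref{lem capacity}}, gives
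\begin{equation}\label{eq barrier}
\dist(H,H_0)\leq C(S+\log m)\,\varepsilon g\qquad\text{on }M\setminus\T .
\end{equation}

Let the supremum $S$ be attained at $x\in\T$, and let $R>1$ be a constant, to be chosen. The function $\dist(H,B)$ is defined across the core, and its Laplacian is at least $-C$ near $N$. So its large value persists on average over the ball $U=B(x,R\varepsilon)$. More precisely, (F3) gives
\[
S\leq C+C\av_U\dist(H,B)
\]
once $m$ is so large that $(R+1)\varepsilon\leq1$.

On $U\cap\T$ the integrand is at most $S\leq CS\varepsilon g$. On $U\setminus\T$ it is bounded by (\ref{eq barrier}) and \emph{Lemma \ref{lem reference}} (2). Thus, throughout $U$,
\[
\dist(H,B)\leq C(S+\log m)\,\varepsilon g+CR\log m .
\]
Since $\av_U\varepsilon g\leq C/R$, we obtain
\[
S\leq\frac CR\,(S+\log m)+CR\log m ,
\]
with $C$ independent of $R$. Choosing $R=2C$ gives $S\leq C\log m$. The second estimate then follows from (\ref{eq barrier}).
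\end{proof}

\subsection{The large mass limit}

\begin{theorem}\label{thm limit}
Let $(A_m,\Phi_m)$ be the monopoles of a fixed datum with $D\neq0$. As $m\to\infty$:
\begin{enumerate}[(1)]
\item near each point of $M\setminus N$, in suitable gauges, $A_m\to A_D$ and $\Phi_m-m\tau\to-\frac g2\tau$ smoothly;
\item $m^{-1}|d_{A_m}\Phi_m|^2d\!\vol\to2\pi[N]$ as measures, and the total masses agree;
\item for the standard datum, the dilations by $m$ about a smooth point of $N$ of multiplicity one converge smoothly on compact sets, up to gauge, to the Prasad-Sommerfield monopole, pulled back to $\R^3\times\C^{n-1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Take a small ball $U$ with closure in $M\setminus N$. If its closure misses $\R\times D$, put $H_U=H_\infty$. Otherwise we may assume it lies in $\{t>0\}$, and we put $H_U=H_+^\pi$ for a fixed local holomorphic projection $\pi$. In both cases $H_U$ is the Dirac monopole, and $\dist(H_0,H_U)\to0$ uniformly, by (\ref{eq two projections}). \emph{Proposition \ref{prop uniform}} then gives $\dist(H,H_U)\to0$.

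The curvature of $H_U$ over $Y$ does not depend on $m$. So by (F7), $h=H_U^{-1}H$ tends to the identity with all its covariant derivatives. In the gauge given by $h^{1/2}$, the difference of the two Chern connections over $Y$ tends to zero smoothly. Its $d\theta$ component is, up to sign, the difference of the Higgs fields.

\medskip
(2) The functions $(m^2-|\phi|^2)/m$ are nonnegative and superharmonic. By (1) they converge to $g$ away from $N$. Such a sequence is precompact in $L^1_{loc}$, so it converges to $g$ in $L^1_{loc}(M)$. Taking Laplacians gives $2m^{-1}|\nabla\phi|^2d\!\vol\to4\pi[N]$. The total masses are given by \emph{Proposition \ref{prop mass}}.

\medskip
(3) At the given point choose holomorphic coordinates $(\zeta,z')$, orthonormal at the origin, such that $D=\{\zeta=0\}$. In the frame $s_-$, $(s_+-s_-)/\zeta$, the bundle and its two subbundles are pulled back from the standard datum of $\{0\}\subset\C$.

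Let $H^\flat$ be the pull-back of the mass $m$ solution for that datum, with Dirac metric $H^\flat_\infty$ and corresponding function $v^\flat$. It comes from a monopole on $\R^3$ of energy $2\pi m$, so of charge one. This is the Prasad-Sommerfield solution \cite{PS,Don1}. By uniqueness, its dilation by $m$ does not depend on $m$. Its curvature is at most $Cm^2(1+mr)^{-2}$, where $r^2=t^2+|\zeta|^2$.

Let $U$ be the ball of radius $\rho=m^{-1/2}$ about the point. By \emph{Proposition \ref{prop uniform}} and \emph{Lemmas \ref{lem reference}} and \emph{\ref{lem capacity}},
\[
\av_U\dist(H,H_\infty)\leq C\frac{(\log m)^2}{m\rho}+C\frac{\varepsilon^2}{\rho^2}\log m\longrightarrow0 .
\]
The same estimate holds for $\dist(H^\flat,H_\infty^\flat)$. Moreover, $\dist(H_\infty,H^\flat_\infty)=|v-v^\flat|$. The rescalings $\rho\,g(\rho\,\cdot)$ converge to $1/r$ in $L^1_{loc}$. This is because $G$ is asymptotically Euclidean on the diagonal and $N$ blows up to a plane, while the distant part of $N$ is controlled as in \emph{Lemma \ref{lem capacity}}. Integrating in $t$ gives $\av_U|v-v^\flat|\to0$. Altogether,
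\[
\av_U\dist(H,H^\flat)\to0 .
\]

On $U$, the form $\omega$ differs from the flat one by $O(\rho)$. So $|\hat F_{H^\flat}|\leq C\rho\,m^2(1+mr)^{-2}$, and the potential of this function over $U$ is at most $C\rho\log m$. By (F6) and (F3), $\dist(H,H^\flat)\to0$ uniformly on the ball of radius $\rho/2$. Since $m\rho\to\infty$, dilating by $m$ and applying (F7) completes the proof.
\end{proof}

\section{Conclusion}\label{sec conclusion}

\subsection{Solution of the realisation problem}

A \emph{coassociative cycle} is a closed integral $4$-current calibrated by $\psi$. This includes coassociative submanifolds, with any positive multiplicity. It is called compact or connected if its support is.

\begin{theorem}\label{thm main}
Let $Z$ be a complete Calabi-Yau $3$-fold such that $M=\R\times Z$ is non-parabolic, and let $N\subset M$ be a nonzero compact connected coassociative cycle. For every $m>0$ there is a smooth non-abelian $G_2$-monopole $(A_m,\Phi_m)$, with structure group $SO(3)$, mass $m$ and energy $2\pi m\vol(N)$, such that
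\[
\boxed{\ \frac1m|d_{A_m}\Phi_m|^2\,d\!\vol\underset{m\to\infty}{\longrightarrow}2\pi[N].\ }
\]
These monopoles converge to a Dirac monopole away from $N$, and blow up to the Prasad-Sommerfield monopole at each smooth point of multiplicity one, in the sense of \emph{Theorem \ref{thm limit}}.
\end{theorem}
\begin{proof}
The form $dt\wedge\mathrm{Im}\,\Omega$ is exact, so (\ref{eq psi}) gives $\vol(N)=\int_N\frac12\omega^2$. By Wirtinger's inequality, almost every tangent plane of $N$ is a positively oriented complex plane tangent to a slice. Regard $N$ as a current in $\{\theta=0\}\subset Y$. It is then closed, integral and positive of bidimension $(2,2)$, so it is an effective holomorphic chain, by King's theorem \cite{Kin}.

The holomorphic function $e^{t+\ii\theta}$ is constant on its compact connected support. Hence $N=\{t_0\}\times D$ for a compact effective divisor $D$. Translate so that $t_0=0$, and apply \emph{Theorems \ref{thm classification}} and \emph{\ref{thm limit}} to the standard datum of $D$.
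\end{proof}

\subsection{Examples}\label{subsec examples}

The volume hypothesis holds for every asymptotically conical Calabi-Yau $3$-fold. The crepant resolutions of Calabi-Yau cones \cite{Coe} provide many with compact divisors. When exceptional divisors meet, their sums are singular coassociative cycles to which \emph{Theorem \ref{thm main}} applies.

Suppose that $D$ is connected and reduced, and that $(L,\ell)$ is trivial. Then $p\in\C^*$, and the data form the line $\C^*/U(1)$. Translating a monopole by $a$ multiplies $\ell$ by $e^{\pm4ma}$. So for every mass there is exactly one such monopole up to translation, just as there is one cycle $\{t\}\times D$ up to translation.

\emph{Theorem \ref{thm classification}} concerns monopoles of K\"ahler type. The following variant of an argument of Lewis \cite{Lew} shows that this condition can be automatic. Here $r$ is the distance from a point of $Z$.

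\begin{proposition}\label{prop automatic}
Let $Z$ be a complete Calabi-Yau $3$-fold with $\Omega=d\eta$, where $\eta$ is a $(2,0)$-form and $|\eta|\leq C(1+r)$. Then every $G_2$-monopole with $\int_{|t|\leq T}(1+r)^2|F_A|^2=O(T)$ is a K\"ahler monopole.
\end{proposition}
\begin{proof}
The connection $A-\Phi\,d\theta$ is a $\mathrm{Spin}(7)$-instanton on the Calabi-Yau $4$-fold $Y$, with holomorphic volume form $\Omega_Y=\ii(dt+\ii d\theta)\wedge\Omega$. Its curvature satisfies $|F|\leq C|F_A|$. For such an instanton, $\beta:=F^{0,2}$ satisfies
\[
\tr(F\wedge F)\wedge\Omega_Y=c\,|\beta|^2d\!\vol
\]
with a constant $c\neq0$ \cite{DT,Lew}.

Now $\Omega_Y$ has a primitive of type $(3,0)$ and of size $O(1+r)$. Only the $(0,4)$ and $(1,3)$ parts of $\tr(F\wedge F)$ pair with it, and each contains a factor $\beta$. So for any cut-off function $\chi$,
\[
\int\chi|\beta|^2\leq C\int|d\chi|\,(1+r)\,|\beta||F| .
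\]
Let the cut-off in $Z$ tend to $1$, and take a cut-off in $t$ at scale $T$. Then $I(T):=\int_{|t|\leq T}|\beta|^2$ satisfies $I(T)\leq CT^{-1/2}I(2T)^{1/2}$. Starting from $I(T)=O(T)$, this gives first $I(T)=O(1)$ and then $I(T)\to0$. Hence $\beta=0$.
\end{proof}

For instance, let $Z$ be the canonical bundle of a K\"ahler-Einstein del Pezzo surface, with Calabi's metric \cite{Cal}. One may take $\eta$ to be the tautological form. On this $G_2$-manifold, \emph{Theorem \ref{thm classification}} therefore accounts for every $G_2$-monopole of finite mass and energy with the above curvature bound.

\subsection{Future developments}

Three questions are left open. The first is the realisation problem for holonomy exactly $G_2$, where there is no holomorphic reduction. The solutions found here could serve as local models for it, including near singular points of the cycle.

The second concerns disconnected cycles whose components lie at different heights and have overlapping projections to $Z$. The datum would then have to vary with the mass.

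The third is the parabolic case, which includes compact $Z$ and the asymptotically cylindrical $3$-folds of \cite{SaE}. There the Higgs field must be unbounded, and one expects a stability argument, as in \cite{SaE,Moc}, to take the place of the Green function.

\appendix
\section{Facts from geometric analysis}\label{app}

\subsection{Potential theory}

Let $M$ be complete with $\mathrm{Ric}\geq0$. Put $V(x,s)=\vol B(x,s)$ and $I(x,r)=\int_r^\infty s\,ds/V(x,s)$. Volumes of balls are doubling, and the constants below depend only on $\dim M$.

\begin{description}
\item[(F1)] $M$ is non-parabolic if and only if $I(x,1)<\infty$. In that case $G(x,y)$ is comparable to $I(x,d(x,y))$ \cite{LY}.

\item[(F2)] A positive harmonic function $u$ on $B(x,r)$ satisfies $|\nabla\log u|\leq C/r$ on $B(x,3r/4)$ \cite{CY}.

\item[(F3)] A nonnegative subharmonic function $u$ on $B(x,r)$ satisfies $\sup_{B(x,r/2)}u\leq C\av_{B(x,r)}u$ \cite{LS}. If only $\Delta u\geq-f$ with $f\geq0$, one applies this to $u-w+\sup w$, where $w$ is the Dirichlet potential of $f$ on the ball. This adds $C\sup w$ to the bound.

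\item[(F4)] $\av_{B(x,r)}G(\cdot,y)\leq CI(x,r)$ for all $y$. Hence the potential of a finite measure tends to zero in mean.
\end{description}

To prove (F4), let $U=B(x,r)$. By (F1) and Fubini's theorem,
\[
\int_UG(\cdot,y)\leq C\int_0^\infty\frac{\vol(U\cap B(y,s))}{V(y,s)}\,s\,ds .
\]
The range $s\leq r$ contributes at most $Cr^2\leq C\vol(U)\,I(x,r)$. For $s\geq r$, one has $V(y,s)\geq cV(x,s)$ whenever the intersection is nonempty.

\subsection{Hermitian Yang-Mills metrics}

\begin{description}
\item[(F5)] A holomorphic bundle over a compact K\"ahler manifold with nonempty smooth boundary has a unique metric with $\Lambda F=0$ and given smooth boundary values \cite{Don3}.

\item[(F6)] For two metrics, $\Delta\dist(H,H')\geq-|\hat F_H|-|\hat F_{H'}|$ in the weak sense, with operator norms \cite[Lemma 25]{Don2}. If both are HYM, then $h=H^{-1}H'$ satisfies $\Delta\tr h=c\,|(\db h)h^{-1/2}|^2$ with $c>0$ \cite[Lemma 3.1]{Sim}.

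\item[(F7)] Consider a ball with bounded K\"ahler geometry, and a metric $H'$ whose curvature is bounded with all its covariant derivatives. If $H$ is HYM and $\dist(H,H')$ is bounded, then all covariant derivatives of $H'^{-1}H$ are bounded on a smaller ball, in terms of these bounds only \cite[Proposition 1]{BS}, \cite[Appendix C]{JW}. By interpolation, they tend to zero if $\sup\dist(H,H')$ does.
\end{description}

\end{document}
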